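\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{thma*}{Theorem A}
\newtheorem*{thmb*}{Theorem B}
\newtheorem*{thmc*}{Theorem C}
\theoremstyle{remark}
\newtheorem{exm}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\opdiv}{div}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calO}{\mathcal O}
\newcommand{\defi}[1]{\textsf{#1}}

\begin{document}

\title[Triangle orbifolds and $x^p+y^p=z^q$]{Solvable covers of triangle orbifolds\\ and the equation $x^p+y^p=z^q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

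\begin{abstract}
Let $q\geq 7$ be prime and let $p$ be a prime that is large compared with $q$. We show that $x^p+y^p=z^q$ has no solution in nonzero coprime integers, provided that the splitting of $q$ in $\Q(\zeta_{pq})$ and the $q$-part of the class group of this field both come from a small subfield. The class number may be divisible by $q$. We verify the hypothesis whenever $(p-1)/2$ is a prime having $q$ as a primitive root, and so prove Beal's conjecture in these signatures with no condition on class numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Motivation}

A solution of $x^a+y^b=z^c$ in coprime integers is an integral point on the orbifold uniformized by the triangle group $\overline{\Delta}(a,b,c)$. Darmon and Granville \cite{DG} proved that a hyperbolic signature admits only finitely many such points, by lifting them to a Galois cover. Clark and Voight \cite{CV} studied the covers with group $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ over a finite field, and named generalized Fermat equations as an intended application. The model for this application is the program of Darmon \cite{Darmon}, whose principal target is
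\begin{equation}\label{eq:fermat}
x^p+y^p=z^q,\qquad \gcd(x,y)=1,\qquad xyz\neq 0,
\end{equation}
where $q$ is a fixed prime and $p$ is a large prime. Beal's conjecture predicts that there is no solution.

This is known for $q=2,3$ by Darmon and Merel \cite{DM} and Poonen \cite{Poonen}. For $q\geq 5$ the group $\overline{\Delta}(q,\infty,\infty)$ is not arithmetic. The modular method is then obstructed by the trivial solutions, and it depends on an open conjecture about Galois images \cite[Conjecture 4.1]{Darmon}; see also \cite{BCDF}. In this paper we use solvable covers of the orbifold, and we rule out solutions that are $q$-adically close to the trivial ones.

\subsection*{Nonexistence}

Let $p>q\geq 7$ be primes and let $L=\Q(\zeta_{pq})$. For $e\mid p-1$, let $L_e\subseteq L$ be the extension of $\Q(\zeta_q)$ of degree $e$. The extension $L/L_e$ is totally ramified above $p$, so the class number $h(L_e)$ divides $h(L)$. We say that $(p,q)$ is \defi{regular above $e$} if
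\begin{enumerate}
\item[(i)] $(p-1)/e$ is prime to $q$ and divides the order of $q$ modulo $p$; and
\item[(ii)] $q\nmid h(L)/h(L_e)$.
\end{enumerate}
Nothing is required of the class group of $L_e$. Every pair is regular above $p-1$.

\begin{thma*}
Let $q\geq 7$ and $p>10^{15}$ be primes. Suppose that $(p,q)$ is regular above some $e$ with $eq\leq p^{1/10}$. Then \eqref{eq:fermat} has no solution.
\end{thma*}

A version with the numerical condition in its original form is Theorem \ref{thm:main}.

\subsection*{Bernoulli numbers}

Condition (ii) involves only the characters that do not come from $L_e$.

\begin{thmb*}
Let $e\mid p-1$ with $q\nmid (p-1)/e$. Suppose that $B_{k,\chi}$ is prime to $q$ for every Dirichlet character $\chi$ modulo $p$ with $\chi^e\neq 1$ and every $1\leq k\leq q-1$ with $\chi(-1)=(-1)^k$. Then \textup{(ii)} holds.
\end{thmb*}

Theorem B is a routine consequence of classical facts. Its use is that the characters of small order, whose Bernoulli numbers are often divisible by $q$, can be absorbed into $L_e$. The other characters can sometimes be handled all at once.

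\begin{thmc*}
Let $p=2\ell+1>10^{15}$ with $p$ and $\ell$ prime. Let $q$ be a prime that is a primitive root modulo $\ell$, with $7\leq q\leq \frac12 p^{1/10}$. Then \eqref{eq:fermat} has no solution.
\end{thmc*}

We expect that for each $q\geq 7$ the hypothesis of Theorem A holds for a set of primes $p$ of density one (Remark \ref{rmk:heur}). We cannot prove that it holds for infinitely many $p$, and it is not known that there are infinitely many pairs as in Theorem C. So our results fall short of solving \eqref{eq:fermat} for all large $p$. They also omit $q=5$ (Remark \ref{rmk:five}).

\subsection*{Earlier work}

For distinct primes $p,q\geq 5$, the survey \cite{RG} lists three solved signatures $(p,p,q)$, namely $(5,5,7)$, $(5,5,19)$, and $(7,7,5)$, all due to Dahmen and Siksek \cite{DS}. The closest general work is that of Mih\u{a}ilescu \cite{Mih07}. Assuming that $q$ is prime to suitable class numbers, he obtains congruences modulo $q^2$ for a solution and reduces \eqref{eq:fermat} to a Fermat equation over a real field. Our Proposition \ref{prop:discs} extends his congruences to the present hypothesis.

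Three recent claims overlap with our results, and we use none of them. Bartolom\'e and Mih\u{a}ilescu claim a solution of \eqref{eq:fermat} for $q>3\sqrt{p\log_2p}$ (see \cite[\S 1.1]{RG}). The preprint \cite{Mih25} claims a solution in general; we could not follow the step there in which divisibility by two Jacobi numbers is taken to imply divisibility by their product. Finally, Alp\"oge and a collaborator have announced a height bound for rational points on curves, quoted in \cite[Assumption 1]{Asiryan}. That bound would settle \eqref{eq:fermat} for $p>q^C$, with $C$ of the order of $10^{17}$.

\subsection*{Method}

A solution is first shown to lie in a $q$-adic disc around $y/x=0$, $\infty$, $1$, or $-1$. In each case we make from it many points on a \emph{single} cyclic cover of the line, of genus less than $q^2$. These points are $q$-adically close together, so their differences can be divided by a power of $q$ in the local Jacobian. The class group obstructs global division, but the obstruction has much smaller rank than the number of points. So many combinations of the divided points are global. Their descent classes are not real, whereas the units of a CM field are real up to roots of unity.

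Descent on cyclic covers of degree $q$ under hypotheses on class groups goes back to Faddeev \cite{Faddeev}, and McCallum \cite{McCallum} combined it with Coleman integration. The idea of outnumbering the class group by conjugates is Eichler's \cite{Eichler}. The substitution in Proposition \ref{prop:cusp} is taken from Kummer's treatment of the second case of Fermat's Last Theorem \cite[Chapter 9]{Washington}.

\subsection*{Organization}

Section 2 contains facts about cyclotomic fields, and Section 3 locates a solution $q$-adically. In Section 4 we divide points in a local Jacobian, and in Section 5 we bound the obstruction to doing so globally. Section 6 excludes the discs. We prove the theorems in Section 7 and end with examples and remarks in Section 8.

\section{Cyclotomic fields}

In this section, we fix notation and record what we need about class groups and units. Until the end of Section 6, the pair $(p,q)$ is regular above $e$.

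Write $\zeta=\zeta_p$, $\omega=\zeta_q$, $K=\Q(\zeta)$, and $\tau_a=\zeta^a+\zeta^{-a}$. A bar denotes complex conjugation. Let $\sigma_a\in\Gal(L/\Q(\omega))$ send $\zeta$ to $\zeta^a$. We identify $H=\Gal(L/L_e)$ with the subgroup of index $e$ in $\F_p^\times$. Put
\[ K_q=K\otimes\Q_q,\qquad L_q=L\otimes\Q_q,\qquad \calO=\Z[\zeta]\otimes\Z_q. \]
The valuation $v$ on an extension of $\Q_q$ is normalized by $v(q)=1$. An element $1+t$ with $v(t)>q/(q-1)$ is a $q$th power, by the binomial series. In $K_q$, which is unramified, $q$th roots are unique.

Let $c$ be the $q$-rank of $\Cl(L)$, and put
\[ m=c+e+q,\qquad R=5q^2m. \]
Until the end of Section 6 we also assume that
\begin{equation}\label{eq:size}
p>16e^2R^2\qquad\text{and}\qquad p-15\geq 2e^8R.
\end{equation}
In particular $q\not\equiv1\pmod p$.

\begin{lem}\label{lem:class}
The following statements hold.
\begin{enumerate}
\item[(a)] $H$ acts trivially on the $q$-parts of $\Cl(L)$ and $\Cl(K)$.
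\item[(b)] $c\leq e(q-1)\log(2pq)/\log q$.
\item[(c)] Each of $K$ and $L$ has at most $e$ primes above $q$. The field $L$ has at most $q-1$ primes above $p$, and each is fixed by $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $q\nmid\#H$, the $H$-invariants in the $q$-part of $\Cl(L)$ form the $q$-part of $\Cl(L_e)$. By (ii), this is everything. The $q$-part of $\Cl(K)$ injects into $\Cl(L)$ because $[L:K]=q-1$. This proves (a).

The field $L_e$ has degree $d=e(q-1)$ and discriminant of absolute value $D\leq(pq)^d$. Every ideal class contains an ideal of norm at most $\sqrt D$, so $h(L_e)\leq D\zeta_{L_e}(2)\leq(2pq)^d$. This gives (b). Part (c) follows from (i) and the total ramification of $L/\Q(\omega)$ above $p$.
\end{proof}

\begin{lem}\label{lem:inv}
Let $\gamma\in L^\times$ have valuation divisible by $q$ at every prime not above $p$. Suppose that $\sigma\gamma/\gamma\in L_q^{\times q}$ for all $\sigma\in H$. Then the class of $\sigma_a\gamma$ in $L^\times/L^{\times q}$ depends only on the coset $aH$. If $\gamma\in K^\times$, the same holds in $K^\times/K^{\times q}$.
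\end{lem}

\begin{proof}
For $\sigma\in H$, the element $\sigma\gamma/\gamma$ has valuation zero above $p$ by Lemma \ref{lem:class}(c). So its $q$th root generates an unramified extension of $L$. The classes with this property form the group $\Hom(\Cl(L),\mu_q)$, on which $H$ acts trivially. The cocycle $\sigma\mapsto\sigma\gamma/\gamma$ is therefore a homomorphism from $H$ to a $q$-group, and it is trivial. The last statement holds because $q\nmid[L:K]$.
\end{proof}

Call a class in $L_q^\times/L_q^{\times q}$ \defi{global} if it is represented by an element of $L^\times$ whose valuations away from $pq$ are divisible by $q$.

\begin{lem}\label{lem:real}
The following statements hold.
\begin{enumerate}
\item[(a)] As $\gamma$ runs over the global classes that are represented by units of $L_q$, the classes $\gamma/\overline\gamma$ span a space of dimension at most $m$.
\item[(b)] Let $\beta=(1+\omega)/(1-\omega)$. The maps $s\mapsto1+qs$ and $s\mapsto 1+q\beta s$ induce injective homomorphisms $\calO/q\to L_q^\times/L_q^{\times q}$.
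\end{enumerate}
\end{lem}

\begin{proof}
In (a), the classes come from elements of $L^\times/L^{\times q}$ with trivial valuations away from $p$. Among these, the classes of units have codimension at most $c+q-1$. For a unit $\gamma$ of $L$, the quotient $\gamma/\overline\gamma$ is a root of unity. So the dimension is at most $c+q$.

For (b), work in a completion of $L$, with uniformizer $1-\omega$. A principal unit of level greater than $q$ is a $q$th power, and one of exact level $j$ with $0<j<q$ is not. If $s$ is a unit, the two elements have levels $q-1$ and $q-2$. The maps are additive because $2(q-2)>q$.
\end{proof}

By the pigeonhole principle, we may fix positive integers
\[ a_1<\dots<a_R\leq2eR\qquad\text{and}\qquad b'<b\leq 2e, \]
all prime to $q$, such that the $a_i$ lie in one coset of $H$ and $b,b'$ lie in one coset of $H$.

\begin{lem}\label{lem:indep}
Each of the families
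\[ s_i=\frac{1-\zeta^{a_i}}{1+\zeta^{a_i}}\qquad\text{and}\qquad s_i'=\frac1{2-\tau_{a_ib}}-\frac1{2-\tau_{a_ib'}}\qquad(1\leq i\leq R) \]
is linearly independent over $\F_q$ in $\calO/q$.
\end{lem}

\begin{proof}
We have $1/(2-\tau_a)=-\zeta^a/(1-\zeta^a)^2$. Clearing denominators in a relation gives a polynomial over $\F_q$ that vanishes at $\zeta\in\calO/q$. Its degree is at most $2(b+b')\sum a_i<16e^2R^2\leq p-1$, so it is zero. The relation therefore holds with $\zeta$ replaced by a variable. Take the largest $i$ with a nonzero coefficient. In the first family, exactly one term has a pole at a primitive $2a_i$th root of unity. In the second, exactly one term has a pole at a primitive $a_ib$th root of unity. Both are impossible.
\end{proof}

\section{Three residue discs}

In this section, we show that a solution is $q$-adically close to one of a few special points.

After changing the sign of $y$, we suppose from now on that
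\begin{equation}\label{eq:minus}
x^p-y^p=z^q,\qquad\gcd(x,y)=1,\qquad xyz\neq0.
\end{equation}
Replacing $(x,y)$ by $(-y,-x)$ if necessary, we assume that $q\nmid x$, and we put $u=y/x$. For $a\in\Z/p\Z$, let $\eta_a=x-\zeta^ay$. These elements have product $z^q$ and are pairwise coprime away from $p$. So their valuations away from $p$ are divisible by $q$. For $a\neq0$ they are conjugate, so they have the same valuation above $p$. They are then also units above $q$, since $q\not\equiv1\pmod p$.

\begin{prop}\label{prop:discs}
Either $q^2\mid y$, or $x\equiv y\pmod q$, or $x\equiv-y\pmod q$.
\end{prop}

\begin{proof}
Let $\gamma=\eta_1/\eta_{-1}$, so that $(\gamma)=\mathfrak b^q$ for an ideal $\mathfrak b$ of $K$. By Lemma \ref{lem:class}(a), the ideal $\sigma_b\mathfrak b/\sigma_{b'}\mathfrak b$ is principal. So $\gamma'=\sigma_b\gamma/\sigma_{b'}\gamma$ is a unit times a $q$th power. Then $\gamma'^2=\gamma'/\overline{\gamma'}$ is a root of unity of $K$ times a $q$th power, and hence $\gamma'\in K^{\times q}$.

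The Fermat quotient $\eta\mapsto(\eta^q/\sigma_q\eta-1)/q$ is a homomorphism $\calO^\times\to\calO/q$. Its value at $1-u\zeta^a$ is $-N(\zeta^a)/(1-u\zeta^{aq})$, where
\[ N(Z)=\sum_{i=1}^{q-1}\frac{u^iZ^i}{i}+\frac{u^q-u}{q}Z^q\in\F_q[Z]. \]
Put
\[ G(Z)=N(Z)(1-uZ^{-q})-N(Z^{-1})(1-uZ^q),\qquad \Phi(Z)=\frac{G(Z)}{(1-uZ^q)(1-uZ^{-q})}. \]
Since $\gamma'$ is a $q$th power, $\Phi(\zeta^b)=\Phi(\zeta^{b'})$ in $\calO/q$. Clearing denominators gives a polynomial of degree at most $2q(b+b')<p-1$. So $\Phi(Z^b)=\Phi(Z^{b'})$ in $\F_q(Z)$. Comparing degrees shows that $\Phi$ is constant, and $\Phi(Z^{-1})=-\Phi(Z)$ then gives $G=0$.

The coefficients of $Z^2$ and $Z^q$ in $G$ are $(u^2-u^{q-1})/2$ and $(u^q-u)/q$. If $q\nmid y$, the first gives $u\equiv\pm1\pmod q$. If $q\mid y$, the second gives $q^2\mid y$.
\end{proof}

\section{Descent and division on cyclic covers}

In this section, we recall the descent map for a cyclic cover, and we compute it on a point divided by a power of $q$.

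Let $F$ be a field of characteristic zero. Let $C$ be a smooth projective curve $Y^q=f(X)$, where $f\in F(X)$ is nonconstant and its zeros and poles have order prime to $q$. Suppose that $C(F)\neq\emptyset$, and let $J$ be the Jacobian. Let $W$ be the Galois set of finite zeros and poles of $f$, and put $M=\mu_q^W/\mu_q$, with $\mu_q$ embedded diagonally. By Kummer theory, a Galois-equivariant family $(x_\theta)_{\theta\in W}$ of nonzero elements defines a class in $H^1(F,M)$.

We use two standard facts \cite[\S\S 6, 9]{PS}. First, the kernel on $J$ of $1-\omega$, where $\omega$ acts on $Y$, is generated by differences of ramification points. Second, there is a homomorphism
\[ \delta:J(F)\to H^1(F,M),\qquad \delta\Bigl(\sum n_PP\Bigr)=\Bigl(\prod(X(P)-\theta)^{n_P}\Bigr)_{\theta\in W}, \]
for divisors avoiding the points above $W\cup\{\infty\}$. It is the composite of the Kummer map $J(F)\to H^1(F,J[q])$ with the map induced by a Galois-equivariant homomorphism $J[q]\to M$.

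The second fact holds whether or not $\infty$ is a branch point. Indeed, write $\opdiv(X-\theta)=qP_\theta-\mathfrak m$. If $qE=D+\opdiv g$ with $g(\mathfrak m)=1$, then Weil reciprocity shows that $(X-\theta)(E)/g(P_\theta)$ is a $q$th root of $(X-\theta)(D)$. Taking $D=0$ defines $J[q]\to M$, and the general case identifies the two cocycles.

\begin{prop}\label{prop:div}
Let $F$ be a finite extension of $\Q_q$. Suppose that $f(0)=1$, that $v(\theta)\leq1/(q-1)$ for all $\theta\in W$, and that $v(f(X)-1)>q/(q-1)$ on the disc
\[ \mathcal D=\Bigl\{X:v(X)>\frac{q+2}{2(q-1)}\Bigr\}. \]
For $X\in\mathcal D$ let $Q(X)=(X,f(X)^{1/q})$, the root being given by the binomial series. Let $n\geq0$, and let $\xi\in F$ satisfy $v(\xi)\geq n+1$. Then there exists $E\in J(F)$ such that
\[ q^nE-[Q(\xi)-Q(0)]\text{ is torsion}\qquad\text{and}\qquad\delta(E)=\bigl(1-q^{-n}\xi/\theta\bigr)_{\theta\in W}. \]
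\end{prop}

\begin{proof}
Put $\rho=(q-2)/(q-1)$. Since $q\geq7$, the closed disc $v(X)\geq\rho$ lies in $\mathcal D$. Expand
\[ \Psi(T)=(1-\xi T)^{1/q^n}=\sum_{k\geq 0}\psi_kT^k. \]
Then $v(\psi_k)\geq k-v(k!)\geq k\rho$. Factor the truncation in degree $N\geq1$ as $\Psi_N(T)=\prod_j(1-r_jT)$. By the Newton polygon, $v(r_j)\geq\rho$. So we may define
\[ E_N=\sum_j[Q(r_j)-Q(0)]\in J(F). \]

Let $\nu$ be a holomorphic differential on $C$. Its pullback to $\mathcal D$ has a primitive $\sum_{k\geq1}c_kX^k$ that converges on $\mathcal D$. On an open disc, the abelian integral equals the formal integral, whatever the reduction type of the curve \cite[\S 3]{KRZ}. Therefore
\[ \langle\nu,\log E_N\rangle=\sum_kc_k\sum_jr_j^k. \]
Taking the logarithm of $\Psi$ shows that $\sum_jr_j^k=q^{-n}\xi^k$ for $k\leq N$. For all $k$, both sides have valuation at least $k\rho$, and $v(c_k)+k\rho\to\infty$. Hence
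\[ \log E_N\to q^{-n}\log[Q(\xi)-Q(0)]. \]
Let $E$ be a limit point of the $E_N$ in the compact group $J(F)$. The kernel of $\log$ is torsion, so $E$ has the first property.

We have $\delta(E_N)=(\Psi_N(1/\theta))_\theta$. For $k\geq2$,
\[ v(\psi_k\theta^{-k})\geq k\rho-v(k!)\geq2\rho>q/(q-1). \]
So $\Psi_N(1/\theta)$ equals $1-q^{-n}\xi/\theta$ up to a $q$th power in $F(\theta)$. Finally $\delta$ kills the open subgroup $qJ(F)$, so $\delta(E)$ has the same value.
\end{proof}

One of our curves has irrational branch points. For it we need to simplify the descent class.

\begin{lem}\label{lem:AS}
Let $t,\gamma\in\calO$, with $t$ and $1-t$ units and $\gamma^q\equiv t\pmod q$. Write $t/\gamma^q=1+q\kappa$, and let $B=\calO[\vartheta]/(\vartheta^q-t)$. Suppose that $s,w\in\calO$ satisfy
\[ w^q-w\equiv\frac{s\gamma}{(1-\gamma)^2}\pmod q. \]
Then in $B^\times/B^{\times q}$ we have
\[ 1+\frac{qs}{1-\vartheta}=1+q\Bigl(\frac s{1-\gamma}+\kappa w^q\Bigr). \]
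\end{lem}

\begin{proof}
Write $\vartheta=\gamma(1+\pi)$, and let $I=q^2B+q\pi^2B$. From $(1+\pi)^q=1+q\kappa$ we get $\pi^q\equiv q(\kappa-\pi)\pmod I$.

For $a\in\pi^2B$ we have $a^q\in q^2B$. So $(1+a)^q\equiv1+q(a+\frac{q-1}2a^2+\dots+a^{q-1})\pmod{q^2}$. The polynomial in parentheses permutes the nilpotent ideal of $B/q$ generated by $\pi^2$. As $1+q^2B$ consists of $q$th powers, so does $1+I$.

Modulo $I$ we have
\[ (1+w\pi)^q\equiv1+q\bigl(\kappa w^q-(w^q-w)\pi\bigr),\qquad 1+\frac{qs}{1-\vartheta}\equiv1+qs\Bigl(\frac1{1-\gamma}+\frac{\gamma\pi}{(1-\gamma)^2}\Bigr). \]
In the product of these two elements, the terms in $\pi$ cancel.
\end{proof}

\section{From local to global division}

In this section, we show that most combinations of locally divided points are global.

Let $\Gamma$ be the Galois group of the maximal extension of $L$ unramified outside $pq$. For a finite $\Gamma$-module $A$ of $q$-power order, write
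\[ H^i(A)=H^i(\Gamma,A),\qquad H^i_q(A)=\bigoplus_{\mathfrak q\mid q}H^i(L_{\mathfrak q},A). \]
A class in $H^1_q(A)$ is \defi{global} if it comes from $H^1(A)$. For $A=\mu_q$ this agrees with the definition in Section 2. Let $H^i_c(A)$ be the cohomology of the shifted cone of the restriction map on cochains. There is a natural exact sequence
\begin{equation}\label{eq:cone}
\dots\to H^{i-1}_q(A)\to H^i_c(A)\to H^i(A)\to H^i_q(A)\to\cdots.
\end{equation}
Short exact sequences of modules give long exact sequences for $H^i_c$, and $H^0_c(A)=0$. The group $H^1_c(A)$ classifies $A$-torsors for $\Gamma$ together with a point over $L_q$.

\begin{lem}\label{lem:Hc}
If $A$ is an $\F_q$-vector space on which $\Gamma$ acts through a $q$-group, then $\dim H^1_c(A)\leq m\dim A$.
\end{lem}

\begin{proof}
By d\'evissage we may take $A=\F_q$. Then $\dim H^0_q(A)\leq e$. The kernel of $H^1(A)\to H^1_q(A)$ consists of characters unramified outside $p$, so it has dimension at most $c+q-1$. Now apply \eqref{eq:cone}.
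\end{proof}

\begin{prop}\label{prop:global}
Let $C$ be a curve over $L$ as in Section \textup{4}, of genus at most $q^2$ and with good reduction outside $pq$. Suppose that Galois acts on $W$ through a $q$-group. Let $Q_1,\dots,Q_R\in C(L)$ and $E_1,\dots,E_R\in J(L_q)$, and suppose that for some $n\geq0$ all the elements
\[ [Q_i-Q_j]-q^n(E_i-E_j)\in J(L_q) \]
are torsion. Then the space
\[ U=\Bigl\{(u_i)\in\F_q^R:\ \sum_iu_i\delta(E_i)\in H^1_q(M)\text{ is global}\Bigr\} \]
has dimension at least $q^2m-1$.
\end{prop}

\begin{proof}
The module $J[q]=J[(1-\omega)^{q-1}]$ is a successive extension of copies of $J[1-\omega]$. So $\Gamma$ acts on it through a $q$-group, and Lemma \ref{lem:Hc} gives $\dim H^1_c(J[q])\leq2q^2m$. Since $H^0_c=0$, the functor $H^1_c$ is left exact. Hence $H^1_c(J[q^n])$ has $q$-rank at most $2q^2m$, whatever the value of $n$. The torsion subgroup of $J(L_q)$ has $q$-rank at most $2q^2e\leq 2q^2m$.

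Let $\Lambda\subset\Z^R$ be the lattice of vectors with sum zero. For $\lambda\in\Lambda$, put $D(\lambda)=\sum\lambda_iQ_i$ and $E(\lambda)=\sum\lambda_iE_i$. Let $\Lambda_1$ be the kernel of $\lambda\mapsto D(\lambda)-q^nE(\lambda)$, which takes torsion values. For $\lambda\in\Lambda_1$, the torsor of $q^n$-division points of $D(\lambda)$ is unramified outside $pq$ and has the local point $E(\lambda)$. This defines a homomorphism $\Lambda_1\to H^1_c(J[q^n])$; let $\Lambda_2$ be its kernel.

For $\lambda\in\Lambda_2$ we have $E(\lambda)\in J(L)$, so $\delta(E(\lambda))$ is global. The group $\Lambda/\Lambda_2$ has $q$-rank at most $4q^2m$. So the image of $\Lambda_2$ in $\Lambda/q\Lambda$ has dimension at least $R-1-4q^2m=q^2m-1$.
\end{proof}

We will check good reduction at a prime not above $q$ in the usual way. It suffices that, after a local change of coordinates, the branch points remain distinct in the reduction and $f$ has unit leading coefficient.

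\section{Excluding the discs}

In this section, we rule out each alternative of Proposition \ref{prop:discs}. We apply Proposition \ref{prop:div} at all primes above $q$ at once.

\begin{prop}\label{prop:minus}
No solution of \eqref{eq:minus} has $x\equiv-y\pmod q$.
\end{prop}

\begin{proof}
We have $x\neq-y$, since $2$ is not a $q$th power. Write $(x+y)/(x-y)=q^{n+1}\varepsilon$, with $n\geq0$ and $\varepsilon$ a $q$-adic unit. Put
\[ \xi=\frac{x+y}{x-y}\cdot\frac{1-\zeta}{1+\zeta},\qquad\xi_i=\sigma_{a_i}\xi=q^{n+1}\varepsilon s_i. \]
A direct calculation gives
\[ \frac{1-\xi^2}4=\frac{\eta_1\eta_{-1}}{(2+\tau_1)\eta_0^2}, \]
and $2+\tau_1$ is a unit. Every conjugate of $1-\xi^2$ is $1$ modulo $q^2$. So Lemma \ref{lem:inv} applies to $(1-\xi^2)/4$. It shows that the curve
\[ C:\ (1-\xi_1^2)Y^q=1-X^2 \]
has points $Q_i\in C(K)$ with $X(Q_i)=\xi_i$. In the coordinate $(1+X)/2$, the branch points are $0,1,\infty$, and we see that $C$ has good reduction outside $pq$.

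Over $K_q$, we rescale $Y$ to obtain $Y^q=1-X^2$. This curve satisfies the hypotheses of Proposition \ref{prop:div}, and $Q_i=Q(\xi_i)$ by uniqueness of $q$th roots. We obtain points $E_i$ to which Proposition \ref{prop:global} applies. Map $M$ to $\mu_q$ by dividing the component at $\theta=-1$ by the component at $\theta=1$. We find that for $(u_i)\in U$ the class
\[ \gamma=1+2q\varepsilon\sum u_is_i \]
is global. Since $\overline{s_i}=-s_i$, the class $\gamma/\overline\gamma$ is that of $1+4q\varepsilon\sum u_is_i$. By Lemmas \ref{lem:indep} and \ref{lem:real}, we get $\dim U\leq m$. This contradicts Proposition \ref{prop:global}.
\end{proof}

In the next case, the solution is close to a point of the orbifold with stabilizer of order $q$. Extracting a root produces $q$ such points, and we use a cover branched at four that are away from the solution.

\begin{prop}\label{prop:cusp}
No solution of \eqref{eq:minus} has $x\equiv y\pmod q$.
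\end{prop}

\begin{proof}
For $a\neq0$, put
\[ N_a=\frac{\eta_a\eta_{-a}}{2-\tau_a}=xy+\frac{(x-y)^2}{2-\tau_a}. \]
All the $N_a$ are congruent to the unit $xy$ modulo $q^2$. By Lemma \ref{lem:inv}, there is $r\in K$ with $r^q=N_b/N_{b'}$. We have
\begin{equation}\label{eq:r}
r^q-1=\frac{(x-y)^2}{N_{b'}}\Bigl(\frac1{2-\tau_b}-\frac1{2-\tau_{b'}}\Bigr).
\end{equation}
The factor in parentheses is a unit away from $p$. So the valuations of $r^q-1$ away from $p$ are divisible by $q$. At a prime of $L$ not above $pq$ where $r$ is integral, at most one of the elements $r-\omega^j$ is a nonunit. At a prime where $r$ is not integral, they all have the same valuation. Hence every quotient $(r-\omega^j)/(r-\omega^k)$ has valuations divisible by $q$ away from $pq$.

Write $(x-y)^2/(xy)=q^{n+2}\varepsilon$, with $n\geq 0$ and $\varepsilon$ a $q$-adic unit. Put $\xi_i=\sigma_{a_i}r-1$. By \eqref{eq:r} and uniqueness of $q$th roots in $K_q$,
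\[ \xi_i\equiv q^{n+1}\varepsilon s_i'\pmod{q^{n+2}}. \]
For $j=1,2$, let
\[ f_j(X)=\frac{(1+X-\omega^j)(1+X-\omega^{-j})}{2-\omega^j-\omega^{-j}}=1+X+\frac{X^2}{2-\omega^j-\omega^{-j}}, \]
and let $f=f_1/f_2$. Its branch points $\omega^{\pm j}-1$ have valuation $1/(q-1)$. On $\mathcal D$ we have
\[ v(f(X)-1)\geq2v(X)-\frac2{q-1}>\frac q{q-1}. \]
So $f$ satisfies the hypotheses of Proposition \ref{prop:div}.

The coefficients of $f$ are fixed by every $\sigma_a$, and every $\sigma_ar-1$ lies in $\mathcal D$. So Lemma \ref{lem:inv} applies to $f(r-1)$. It shows that the curve
\[ C:\ f(\xi_1)Y^q=f(X) \]
has points $Q_i\in C(L)$ with $X(Q_i)=\xi_i$. This curve has genus $q-1$ and good reduction outside $pq$.

Over a completion of $L$ above $q$, rescale $Y$ to obtain $Y^q=f(X)$. Then $Q_i=\alpha_iQ(\xi_i)$ for a deck transformation $\alpha_i$, which may depend on the prime. Now $f$ is a M\"obius function of $X^2/(1+X)$. So the involution $1+X\mapsto1/(1+X)$, $Y\mapsto Y$ has quotient of genus zero. It fixes the points $\alpha_iQ(0)$, and so their differences are $2$-torsion. Let $E_i$ be the image under $\alpha_i$ of the point given by Proposition \ref{prop:div} for $\xi_i$. Then Proposition \ref{prop:global} applies. Applying $\alpha_i$ does not change the value of $\delta$.

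Map $M$ to $\mu_q$ by dividing the component at $\omega-1$ by the component at $\omega^{-1}-1$. Since $1/(1-\omega)-1/(1-\omega^{-1})=\beta$, we find that for $(u_i)\in U$ the class
\[ \gamma=1+q\beta\varepsilon\sum u_is_i' \]
is global. The $s_i'$ are real and $\overline\beta=-\beta$. So $\gamma/\overline\gamma$ is the class of $1+2q\beta\varepsilon\sum u_is_i'$. Lemmas \ref{lem:indep} and \ref{lem:real} give $\dim U\leq m$, a contradiction.
\end{proof}

In the last case, the points come from rotating the solution by $p$th roots of unity. The cover has two stages. The first stage makes the derivative of $f$ divisible by $q$, as Proposition \ref{prop:div} needs.

\begin{prop}\label{prop:zero}
No solution of \eqref{eq:minus} has $q^2\mid y$.
\end{prop}

\begin{proof}
\emph{Step} 1: \emph{the curve.} Let $v(u)=n+2$. For $8\leq k\leq(p-1)/2$, put $S_k=\zeta^ku+\zeta^{-k}u^{-1}$, so that
\[ \eta_{k+a}\eta_{k-a}=\zeta^kxy\,(S_k-\tau_a). \]
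Consider
\[ A_k=\frac{S_k-\tau_4}{S_k-\tau_5},\qquad B_k=\frac{S_k-\tau_6}{S_k-\tau_7}. \]
Both are $1$ modulo $q^2$, and both generate $q$th powers of ideals. By Lemma \ref{lem:inv} applied to $\eta_1$, their classes in $K^\times/K^{\times q}$ depend only on the cosets of $H$ containing the eight nonzero residues $k\pm4,\dots,k\pm7$. By \eqref{eq:size}, there is a set $I$ of $R$ values of $k$ on which both classes are constant. Let $A,B$ be the values of $A_k,B_k$ at one $k\in I$.

For $j=6,7$, put $t_j=(\tau_j-\tau_4)/(\tau_j-\tau_5)$. The differences of $\tau_4,\dots,\tau_7$ all generate the same ideal. So $t_j$, $1-t_j$, and $t_6-t_7$ are real units. We have $B_k=\phi(A_k)$, where
\[ \phi(t)=\frac{(1-t_7)(t-t_6)}{(1-t_6)(t-t_7)}. \]
Hence the curve
\[ C:\ BY^q=\phi(AT^q) \]
has points $Q_k\in C(K)$ with $AT(Q_k)^q=A_k$, for $k\in I$. It has $2q$ branch points over the $T$-line, genus $(q-1)^2$, and good reduction outside $q$. The Galois group of $L$ permutes the branch points through a $q$-group.

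\emph{Step} 2: \emph{division.} Over $K_q$, put $X=A^{1/q}T-1$ and rescale $Y$. The curve becomes $Y^q=f(X)$ with $f(X)=\phi((1+X)^q)$. Its branch points are the units $\vartheta-1$ with $\vartheta^q=t_6$ or $t_7$. On $\mathcal D$,
\[ v(f(X)-1)\geq\min\{1+v(X),\,qv(X)\}>q/(q-1). \]
Moreover $Q_k=Q(\xi_k)$, where
\[ \xi_k=A_k^{1/q}-1\equiv q^{n+1}\varepsilon\zeta^k\pmod{q^{n+2}},\qquad\varepsilon=(\tau_5-\tau_4)u/q^{n+2}. \]
Here $\varepsilon$ is a real unit of $\calO$. Apply Propositions \ref{prop:div} and \ref{prop:global}. We obtain a subspace $V\subseteq\sum_{k\in I}\F_q\,\varepsilon\zeta^k$ of $\calO/q$, of dimension at least $q^2m-1$, such that the class
\[ \bigl(1+qs/(1-\vartheta)\bigr)_\vartheta\in H^1_q(M) \]
is global for all $s\in V$. The map $s\mapsto s-\overline s$ is injective on $V$, because $I$ and $-I$ are disjoint.

\emph{Step} 3: \emph{reduction to $\mu_q$.} For $j=6,7$, choose a real $\gamma_j\in\calO$ with $\gamma_j^q\equiv t_j\pmod q$, and define $\kappa_j$ as in Lemma \ref{lem:AS}. Let $\mathcal Z$ be the $\F_q$-space of triples $(s,w_6,w_7)\in(\calO/q)^3$ with
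\begin{equation}\label{eq:AS}
w_j^q-w_j=\frac{s\gamma_j}{(1-\gamma_j)^2}\qquad(j=6,7).
\end{equation}
Define a linear map $\Theta:\mathcal Z\to\calO/q$ by
\[ \Theta(s,w_6,w_7)=s\Bigl(\frac1{1-\gamma_6}-\frac1{1-\gamma_7}\Bigr)+\kappa_6w_6^q-\kappa_7w_7^q. \]
Complex conjugation preserves $\mathcal Z$ and commutes with $\Theta$. Let $\mathcal Z_0$ consist of the triples with $s\in V$. Counting unknowns and equations gives $\dim\mathcal Z_0\geq\dim V$.

Embed $\mu_q$ in $M$ as the families that are constant on the roots of $t_6$ and equal to $1$ on the roots of $t_7$. By Lemma \ref{lem:AS}, for a triple in $\mathcal Z_0$ the class of $1+q\Theta$ in $H^1_q(\mu_q)$ becomes global in $H^1_q(M)$. By \eqref{eq:cone}, its image in $H^2_c(\mu_q)$ lies in the kernel of $H^2_c(\mu_q)\to H^2_c(M)$. This kernel is a quotient of $H^1_c(M/\mu_q)$, so it has dimension at most $2qm$ by Lemma \ref{lem:Hc}. Thus $1+q\Theta$ is itself global on a subspace of $\mathcal Z_0$ of codimension at most $2qm$. By Lemma \ref{lem:real}, we have $\Theta=\overline\Theta$ on a subspace $\mathcal Z_1\subseteq\mathcal Z_0$ with
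\begin{equation}\label{eq:Z1}
\dim\mathcal Z_1\geq(q^2-2q-1)m-1>4m.
\end{equation}

\emph{Step} 4: \emph{the kernel of $\Theta$.} We claim that $\dim\ker\Theta\leq2e$. Work in one residue field of $\calO$. The coefficient of $s$ in $\Theta$ is nonzero there, so $\Theta=0$ expresses $s$ linearly in terms of $w_6^q$ and $w_7^q$. Then \eqref{eq:AS} takes the form $\mathbf w=P\mathbf w^{(q)}$, where $\mathbf w=(w_6,w_7)$, the matrix $P$ has size $2\times2$, and $\mathbf w^{(q)}$ is the vector of $q$th powers.

Solutions of this equation that are independent over $\F_q$ are independent over the residue field. Indeed, take a shortest relation with one coefficient equal to $1$, and apply $\mathbf w\mapsto P\mathbf w^{(q)}$ to it; subtracting shows that all coefficients lie in $\F_q$. So each of the at most $e$ residue fields contributes dimension at most $2$, and the claim follows.

For a triple in $\mathcal Z_1$, the difference between the triple and its conjugate lies in $\ker\Theta$. Since $s\mapsto s-\overline s$ is injective on $V$, the first coordinates of $\mathcal Z_1$ span a space of dimension at most $2e$. By \eqref{eq:AS}, the triples with $s=0$ also form a space of dimension at most $2e$. So $\dim\mathcal Z_1\leq4e$, contradicting \eqref{eq:Z1}.
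\end{proof}

\section{Proof of Theorems}

In this section, we prove Theorems A, B, and C. Theorem A is a consequence of the following statement.

\begin{thm}\label{thm:main}
Let $p>q\geq7$ be primes with $(p,q)$ regular above $e$. Let $c$ be the $q$-rank of the class group of $L_e$, and let $R=5q^2(c+e+q)$. If $p>16e^2R^2$ and $p\geq2e^8R+15$, then \eqref{eq:fermat} has no solution.
\end{thm}

\begin{proof}
The class groups of $L_e$ and $L$ have the same $q$-part. Now combine Propositions \ref{prop:discs}, \ref{prop:minus}, \ref{prop:cusp}, and \ref{prop:zero}.
\end{proof}

\begin{proof}[Proof of Theorem \textup{A}]
Lemma \ref{lem:class} does not use \eqref{eq:size}. Since $7\leq q\leq p^{1/10}$ and $p>10^{15}$, it gives $c+e+q\leq eq\log p$. So $R\leq5eq^3\log p$, and
\[ 16e^2R^2\leq400\,p^{3/5}(\log p)^2<p,\qquad 2e^8R\leq10\cdot7^{-6}p^{9/10}\log p<p-15. \]
Thus Theorem \ref{thm:main} applies.
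\end{proof}

\begin{proof}[Proof of Theorem \textup{B}]
Let $\psi$ be the Teichm\"uller character modulo $q$. The odd characters of $L$ that are nontrivial on $H$ are the $\chi\psi^{k-1}$, with $\chi$ and $k$ as in the statement. The Kummer congruences \cite[Theorems 5.11 and 5.12]{Washington} give $B_{1,\chi\psi^{k-1}}\equiv B_{k,\chi}/k\pmod q$. So these numbers are all prime to $q$. By the class number formula \cite[Theorem 4.17]{Washington}, the relative class numbers of $L$ and $L_e$ have the same $q$-part.

Since $q\nmid\#H$, the $q$-part of $\Cl(L)$ is the direct sum of the $q$-part of $\Cl(L_e)$ and a summand $\mathcal A$ with $\mathcal A^H=0$. We have shown that $\mathcal A^-=0$. The proof of the reflection theorem \cite[Theorem 10.11]{Washington} gives an $H$-equivariant map $\Hom(\Cl(L)^+,\mu_q)\to\Cl(L)^-[q]$. Its kernel comes from the class of $\omega$, which $H$ fixes. So $\Hom(\mathcal A^+,\mu_q)$ injects into $\mathcal A^-$, and $\mathcal A=0$.
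\end{proof}

\begin{proof}[Proof of Theorem \textup{C}]
Take $e=2$, so that $H$ is the group of squares and has order $\ell$. Condition (i) holds because $q\neq\ell$ and $q\not\equiv\pm1\pmod p$. By Theorems A and B, it remains to show that $B_{k,\chi}$ is prime to $q$ when $\chi$ has order $\ell$ or $2\ell$, $1\leq k\leq q-1$, and $\chi(-1)=(-1)^k$.

Let $P_k(X)$ be the Bernoulli polynomial $B_k(X)$ if $k$ is odd, and $B_k(X)-B_k$ if $k$ is even. It has $q$-integral coefficients, and $P_k(1-X)=(-1)^kP_k(X)$. Since $-1\notin H$,
\[ B_{k,\chi}=2p^{k-1}\sum_{a\in H}\chi(a)P_k(a/p), \]
with representatives $0<a<p$. As $a$ runs over $H$, the value $\chi(a)$ runs once over $\mu_\ell$. The prime $q$ is inert in $\Q(\zeta_\ell)$. So if $B_{k,\chi}$ is not prime to $q$, then $P_k(a/p)$ is congruent modulo $q$ to a constant $t$ for $a\in H$. It is then congruent to $(-1)^kt$ for $a\notin H$. The fractions $a/p$ cover every class modulo $q$.

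If $k$ is even, it follows that $P_k$ is constant on $\F_q$. If $k\geq3$ is odd, then $P_k(0)=0$ forces $t=0$, and again $P_k$ is constant. Both cases contradict $P_k(2)-P_k(1)=k$. If $k=1$, then $P_k$ takes $q$ distinct values on $\F_q$, so it cannot take only the values $\pm t$.
\end{proof}

\section{Examples}

In this section, we illustrate the scope of the hypothesis and the limits of the method.

\begin{exm}
Take $q=37$. Then $q$ divides the class number of $\Q(\zeta_{37})$, and hence that of $\Q(\zeta_{37p})$ for every $p$. Nevertheless, Theorem C shows that $x^p+y^p=z^{37}$ has no solution in nonzero coprime integers whenever $p\geq74^{10}$ and $(p-1)/2$ are prime and $37$ is a primitive root modulo $(p-1)/2$.
\end{exm}

\begin{exm}
Take $q=7$, with $p$ as in Theorem C. Then $L_2=\Q(\sqrt{-p},\zeta_7)$. The $7$-part of its class group varies with $p$, and it contains the $7$-part of the class group of $\Q(\sqrt{-p})$. The proof uses only that its rank is $O(\log p)$.
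\end{exm}

\begin{rmk}\label{rmk:heur}
The following is a heuristic and is used nowhere above. Fix $q$, and let $e$ be the largest divisor of $p-1$ composed of primes below a large fixed power of $\log p$. For most $p$ one has $e=p^{o(1)}$, and one expects (i) to hold. The values of a character with $\chi^e\neq1$ then typically generate an extension of $\F_q$ of degree much larger than $\log p$. If the numbers $B_{k,\chi}$ behave like random elements of these fields, the probability that any of them vanishes tends to zero. The analogous nonvanishing is a theorem of Washington when the conductor is a high power of a fixed prime \cite[Chapter 16]{Washington}.
\end{rmk}

\begin{rmk}\label{rmk:five}
The restriction $q\geq7$ comes from Proposition \ref{prop:cusp}. The divisors in the proof of Proposition \ref{prop:div} reach out to $v(X)=(q-2)/(q-1)$. The cover in Proposition \ref{prop:cusp} splits for $v(X)>(q+2)/(2(q-1))$. The first disc lies inside the second exactly when $q>6$.
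\end{rmk}

\begin{thebibliography}{99}

\bibitem{Asiryan} V.~Asiryan, \emph{An explicit conditional height bound for perfect cuboids}, arXiv:2612.17510.

\bibitem{BCDF} N.~Billerey, I.~Chen, L.~Dieulefait, and N.~Freitas, \emph{On Darmon's program for the generalized Fermat equation, I}, J. Reine Angew. Math. \textbf{822} (2025), 107--146.

\bibitem{CV} P.~L.~Clark and J.~Voight, \emph{Algebraic curves uniformized by congruence subgroups of triangle groups}, Trans. Amer. Math. Soc. \textbf{371} (2019), 33--82.

\bibitem{DS} S.~R.~Dahmen and S.~Siksek, \emph{Perfect powers expressible as sums of two fifth or seventh powers}, Acta Arith. \textbf{164} (2014), 65--100.

\bibitem{Darmon} H.~Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. \textbf{102} (2000), 413--449.

\bibitem{DG} H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

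\bibitem{DM} H.~Darmon and L.~Merel, \emph{Winding quotients and some variants of Fermat's last theorem}, J. Reine Angew. Math. \textbf{490} (1997), 81--100.

\bibitem{Eichler} M.~Eichler, \emph{Eine Bemerkung zur Fermatschen Vermutung}, Acta Arith. \textbf{11} (1965), 129--131.

\bibitem{Faddeev} D.~K.~Faddeev, \emph{Invariants of divisor classes for the curves $x^k(1-x)=y^l$ in an $l$-adic cyclotomic field}, Trudy Mat. Inst. Steklov. \textbf{64} (1961), 284--293.

\bibitem{KRZ} E.~Katz, J.~Rabinoff, and D.~Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. \textbf{165} (2016), 3189--3240.

\bibitem{McCallum} W.~G.~McCallum, \emph{On the method of Coleman and Chabauty}, Math. Ann. \textbf{299} (1994), 565--596.

\bibitem{Mih07} P.~Mih\u{a}ilescu, \emph{A cyclotomic investigation of the Catalan--Fermat conjecture}, arXiv:math/0702766.

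\bibitem{Mih25} P.~Mih\u{a}ilescu, \emph{The strong Fermat--Catalan equation}, arXiv:2509.18275.

\bibitem{Poonen} B.~Poonen, \emph{Some Diophantine equations of the form $x^n+y^n=z^m$}, Acta Arith. \textbf{86} (1998), 193--205.

\bibitem{PS} B.~Poonen and E.~F.~Schaefer, \emph{Explicit descent for Jacobians of cyclic covers of the projective line}, J. Reine Angew. Math. \textbf{488} (1997), 141--188.

\bibitem{RG} A.~Ratcliffe and B.~Grechuk, \emph{Generalised Fermat equation: a survey of solved cases}, arXiv:2412.11933.

\bibitem{Washington} L.~C.~Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Graduate Texts in Math., vol.~83, Springer, New York, 1997.

\end{thebibliography}

\end{document}
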